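\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\G}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\CN}{\mathcal N}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CP}{\mathcal P}
\newcommand{\CF}{\mathcal F}
\newcommand{\CU}{\mathcal U}
\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\hgt}{ht}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corA}{Corollary A}
\newtheorem*{corB}{Corollary B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Restrictions of Maass forms]{Estimates of restrictions of Maass forms from $GL(n+1)$ to $GL(n)$ and representation theory}
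\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $L^2$-norm of a tempered Hecke--Maass cusp form for $SL_{n+1}(\Z)$ restricted to $GL_n$. For $n=3$ we prove the bound predicted by the Lindel\"of hypothesis, previously known for $n\le2$. For every $n$ we prove the same bound on compact subsets of $GL_n(\Z)\backslash GL_n(\R)$, and more generally on every set where either the covolume or the shape of the lattice stays bounded. The proof averages a Hermitian form over the group and uses the uniqueness of Rankin--Selberg functionals.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Maass forms}
Let $n\ge1$ and $N=n+1$. Put
$$G=\{g\in GL_N(\R):|\det g|=1\},\qquad K=O(N),\qquad \G=GL_N(\Z).$$
Throughout, $F$ is an even Hecke--Maass cusp form for $SL_N(\Z)$, viewed as a function on $\G\backslash G/K$ of $L^2$-norm one. We write $\lambda$ for its Laplace eigenvalue and $i\alpha_1,\dots,i\alpha_N$ for its Langlands parameters. As in \cite{LY} and \cite{LLY}, we take $F$ tempered at infinity, which means that the $\alpha_j$ are real. Nothing is assumed about their spacing or about the Hecke eigenvalues.

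The first Fourier coefficient $A_F(1)$ is normalized as in \cite[Proposition 3.1]{LLY}:
\begin{equation}\label{first}
|A_F(1)|^2\cdot\Res_{s=1}L(s,F\times\bar F)=c_n>0 .
\end{equation}

\subsection{Restrictions to $GL(n)$}
Embed $H=GL_n(\R)$ in $G$ by $h\mapsto|\det h|^{-1/N}\mathrm{diag}(h,1)$, so that $\G_H=\G\cap H=GL_n(\Z)$. We are interested in the size of
$$\CN(F)=\int_{\G_H\backslash H}|F(h)|^2\,dh$$
as $\lambda\to\infty$. This is a restriction to a totally geodesic submanifold of codimension $n$. The problem is to prove that
\begin{equation}\label{goal}
\CN(F)\ll_{n,\eps}\lambda^\eps|A_F(1)|^2 .
\end{equation}

For $n=1$ this is a result of Ghosh, Reznikov and Sarnak \cite{GRS}. For $n=2$ the question was raised by Sarnak \cite{Sa2} and answered by Li and Young \cite{LY}, using the Kuznetsov and Voronoi formulas. Li, Liu and Young \cite{LLY} conjectured that $\CN(F)$ has order $\log\lambda$ for every $n$. They obtained $\CN(F)\ll\lambda^\eps$ under four hypotheses: the generalized Lindel\"of hypothesis, temperedness of all forms of lower rank, a weighted local Weyl law, and $|A_F(1)|^2\ll\lambda^\eps$. To our knowledge \eqref{goal} has not been proved for any $n\ge3$, even with the integral restricted to a compact set.

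\subsubsection{Forms on $GL(4)$}
Our first result settles the case $n=3$.

\begin{thmA}
Let $n\le3$. For any $\eps>0$ we have $\CN(F)\ll_\eps\lambda^\eps|A_F(1)|^2$.
\end{thmA}

It gives a Lindel\"of-on-average bound for $L$-functions of degree $12$. We use the sign conventions of \cite{LLY} and list parameters in decreasing order.

\begin{corA}
Let $n=3$. Let $f$ run over the tempered Hecke--Maass cusp forms for $SL_3(\Z)$, with parameters $i\beta_1,i\beta_2,i\beta_3$. Let $I(f)$ be the set of real $t$ such that $\alpha_k\ge t+\beta_k\ge\alpha_{k+1}$ for $k=1,2,3$. Then
$$\sum_f\int_{I(f)}\frac{|L(\frac12+it,F\times\bar f)|^2}{\prod_{j,k}(1+|t+\beta_k-\alpha_j|)^{1/2}}\,dt\ll_\eps\lambda^\eps .$$
\end{corA}

The denominator is the square root of the analytic conductor, and the ranges in which the conductor drops are included.

\subsubsection{Forms of arbitrary rank}
Write $h^\iota={}^th^{-1}$. Let $\theta(h)\ge1$ be the number of vectors of length at most one in the lattice $\Z^nh$. Put $\kappa=\max\{0,\frac{n-3}{n+1}\}$ and
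$$\varpi(h)=\min\{\theta(h),|\det h|^\kappa\}\quad\text{if }|\det h|\ge1 .$$
If $|\det h|<1$, put $\varpi(h)=\varpi(h^\iota)$. Our main result is the following.

\begin{thmB}
For any $n\ge1$ and $\eps>0$,
$$\int_{\G_H\backslash H}|F(h)|^2\,\frac{dh}{\varpi(h)}\ll_{n,\eps}\lambda^\eps|A_F(1)|^2 .$$
\end{thmB}

For $n\le3$ we have $\varpi=1$, and this is Theorem A. In general $\varpi$ is bounded on two kinds of non-compact sets.

\begin{corB}
Let $n\ge1$ and $C\ge1$. Let $\Sigma\subset\G_H\backslash H$ consist of those $h$ which satisfy at least one of the following conditions:
\begin{enumerate}
\item $C^{-1}\le|\det h|\le C$;
\item every nonzero vector of $\Z^nh$ has length at least $C^{-1}|\det h|^{1/n}$.
\end{enumerate}
Then $\int_\Sigma|F|^2dh\ll_{n,C,\eps}\lambda^\eps|A_F(1)|^2$. In particular this bound holds on every fixed compact set.
\end{corB}

\subsection{The method}
We start from the idea of Reznikov's paper \cite{Re} on geodesic restrictions, which builds on \cite{BR}. The restriction norm is the value at a $K$-fixed vector of a non-negative Hermitian form attached to a closed orbit. The average of this form over a neighborhood in the group is dominated by an integral over the whole automorphic space. Uniqueness of invariant functionals converts that inequality into a statement about an explicit model, where it is combined with the spectral density of the $K$-fixed vector. In \cite{Re} a power of $\lambda$ is lost in the range where this density is large.

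Here the density is at most about $Q^{-1/2}$, where $Q$ is the analytic conductor on $GL(n+1)\times GL(n)$. The sheets of the $H$-orbit near a lattice $\Lambda$ are indexed by pairs $(x,y)\in\Lambda\times\Lambda^*$. We attach positive operators $D_x$ and $E_y$ to the two vectors. Uniqueness, in the form of the local functional equation, shows that they almost commute and that their product behaves like $Q$. We are thus led to a sum of Hermitian forms
$$\sum_{x,y}\|E_y^{-b}D_x^{-a}v\|^2,\qquad a+b\approx\tfrac12 .$$
The main new step, Theorem \ref{average}, bounds this double sum by the two single sums of $\|D_x^{-1/2}v\|^2$ and of $\|E_y^{-1/2}v\|^2$, up to $\eps$ in the exponents and the factor $\varpi$. Each single sum is an operator-valued Eisenstein series and can be unfolded. The conductor-dropping ranges need no separate treatment.

\subsection{Remarks}

1. For $n\ge4$ we do not prove \eqref{goal} in full. What is missing is the region where $|\det h|$ is large and $\Z^nh$ nevertheless has many short vectors, together with its image under $\iota$. There we lose the factor $\varpi$.

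2. The factor $|A_F(1)|^2$ is expected to be $\lambda^{o(1)}$, which is a question about Landau--Siegel zeros. It is present in \cite{LY} as well. Under temperedness, Weyl law and spacing hypotheses, \cite{LLY} prove $\CN(F)\gg\lambda^{-\eps}|A_F(1)|^2$, so Theorem A should be sharp. For comparison, the general restriction estimates of \cite{BGT} give $\lambda^{(n-1)/2}$ on compact sets when $n\ge3$.

3. Several ingredients have earlier sources. The method of \cite{BR} was applied to $GL(3)\times GL(2)$ by Frahm and Su \cite{FS}. Majorizing by an Eisenstein series and its dual, and then unfolding, is the device of Blomer \cite{Bl} for $GL(n)\times GL(n)$. Jana and Nelson \cite{JN} combine the Whittaker--Plancherel formula with the local functional equation to get estimates uniform in the conductor. Lemma \ref{commute} is an analog of the star--triangle relation between powers of position and momentum on the line.

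\medskip
Section \ref{reps} introduces the operators $D_x$ and $E_y$. Section \ref{lattices} proves the inequality between Hermitian forms on a fixed lattice. Section \ref{restriction} estimates the spectral density and proves the results above.

\section{Representation theory and Maass forms}\label{reps}

\subsection{Automorphic representations}
Let $X=\G\backslash G$. The form $F$ generates an irreducible tempered representation $(\pi,V)$ of $G$. It comes with an isometry $\nu:V\to L^2(X)$ and a $K$-fixed unit vector $e_0$ such that $\nu(e_0)=F$. We extend $\pi$ to $GL_N(\R)$ trivially on the center. Let $V_0$ be the space of vectors $\int\pi(g)e_0\,dm(g)$, where $m$ is a compactly supported complex measure. It is $G$-stable and consists of smooth vectors.

A point $g\in X$ determines the lattice of rows $\Lambda_g=\Z^Ng$ and the dual lattice of columns $\Lambda_g^*=g^{-1}\Z^N$. The letter $x$ always denotes a row and $y$ a column, so $xy$ is a number. We put $x_0=(0,\dots,0,1)$, $y_0={}^tx_0$, and
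$$T=2+\max_j|\alpha_j|\asymp\lambda^{1/2},\qquad\Delta=\prod_{i<j}(1+|\alpha_i-\alpha_j|)\ll T^{N^2}.$$
Fix $0<\eps<1/(10N)$. Implied constants may depend on $n$, on $\eps$, and on fixed exponents and compact sets, but never on $F$. The constants in exponents $O(1)$ and $O(\eps)$ depend only on $n$.

The dual form $F(g^\iota)$ generates $\pi\circ\iota$. It has the same $T$, $\Delta$ and $L(s,F\times\bar F)$ as $F$. Every statement about rows therefore has a counterpart for columns.

\subsection{The Kirillov model}
Let $U_n\subset H$ be the upper unipotent subgroup and $\psi$ its standard generic character. Let $W_v$ be the Whittaker function of a smooth vector $v$. Suitably normalized, the map $v\mapsto W_v|_H$ identifies $V$ with $L^2(U_n\backslash H,\psi)$ (see \cite{JS}, \cite{Ba}). The mirabolic subgroup
$$P=\{p\in G:x_0p\in\R_{>0}\,x_0\}$$
acts irreducibly on this space, and the action does not depend on $\pi$.

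Let $D$ be multiplication by $|\det h|$ in this model. It is positive and self-adjoint, and
\begin{equation}\label{semi}
\pi(p)D\pi(p)^{-1}=d(p)D,\qquad d(p)=|x_0p|^{-N}\quad(p\in P).
\end{equation}
Hence $D_{x_0g}=\pi(g)^{-1}D\pi(g)$ defines an operator $D_x$ for each $x\ne0$. Let $E_y$ be the operator obtained in the same way from $\pi\circ\iota$ and the row ${}^ty$, and put $E=E_{y_0}$. Then
$$D_{xg}=\pi(g)^{-1}D_x\pi(g),\qquad E_{g^{-1}y}=\pi(g)^{-1}E_y\pi(g),$$
and $D_{tx}=|t|^ND_x$, $E_{ty}=|t|^NE_y$ for real $t\neq0$.

Write $\G_\R(s)=\pi^{-s/2}\G(s/2)$. By Stade's formula \cite{St2}, the function $\G_\R(Ns)\|D^{(s-1)/2}e_0\|^2$ is proportional to $\prod_{i,j}\G_\R(s+i\alpha_i-i\alpha_j)$ for $s\ge1$. By Landau's lemma on Mellin transforms of positive measures, this remains true for $s>0$. Dividing by the value at $s=1$ and using Stirling's formula, we get
\begin{equation}\label{moments}
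\|D_x^{c}\pi(g)e_0\|\asymp(\Delta|xg|^N)^c\qquad\text{for fixed }c>-\tfrac12 .
\end{equation}
In particular $V_0$ lies in the domain of $D_x^c$ for all $c>-\frac12$.

\begin{lem}\label{ortho}
Fix $s>0$. For $v$ in the domain of the operator on the left,
\begin{align*}
\|D_x^{-s/2}v\|^2&\asymp\Delta\int_G(\Delta|xg|^N)^{-s}\,|\la v,\pi(g)e_0\ra|^2\,dg,\\
\|E_y^{-s/2}v\|^2&\asymp\Delta\int_G(\Delta|g^{-1}y|^N)^{-s}\,|\la v,\pi(g)e_0\ra|^2\,dg .
\end{align*}
\end{lem}

\begin{proof}
It suffices to treat the first formula with $x=x_0$. By Mackey theory the regular representation of $P$ is a multiple of $V|_P$, so $V|_P$ is square integrable. The orthogonality relations of Duflo and Moore \cite{DM} read
$$\int_P|\la v,\pi(p)u\ra|^2\,d_lp=c\,\|v\|^2\,\|D^{-1/2}u\|^2,$$
where $d_lp$ is a left Haar measure. Indeed, the operator in these relations is determined up to a scalar by its semi-invariance, and \eqref{semi} identifies it with $D^{-1/2}$. The constant $c$ depends only on $n$.

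Apply this to $D^{-s/2}v$ and $u=D^{s/2}e_0$. By \eqref{semi},
$$\int_Pd(p)^s|\la v,\pi(p)e_0\ra|^2\,d_lp=c\,\|D^{-s/2}v\|^2\,\|D^{(s-1)/2}e_0\|^2 .$$
Now use \eqref{moments} and the decomposition $G=PK$, $dg=d_lp\,dk$.
\end{proof}

\subsection{Uniqueness of invariant functionals}
Let $\sigma$ be an irreducible tempered representation of $H$. For smooth $v$, let $\hat v(\sigma)$ be the Rankin--Selberg functional
$$W'\longmapsto\int_{U_n\backslash H}W_v(h)W'(h)\,dh$$
on the $\psi^{-1}$-Whittaker model of $\sigma$. The integral converges absolutely since $\pi$ is tempered. By the Whittaker--Plancherel theorem (\cite{Wa}, \cite{BP}), the map $v\mapsto\hat v$ decomposes $V|_H$ as a multiplicity free direct integral over the tempered dual. A function of $\sigma$ thus acts on $V$ as a multiplier. With $\sigma_\tau=\sigma\otimes|\det|^{i\tau}$ we have
\begin{equation}\label{shift}
\widehat{D^{i\tau}v}(\sigma)=\hat v(\sigma_\tau).
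\end{equation}

Let $J_m\in GL_m$ be the antidiagonal permutation matrix. The functions $\widetilde W_v(g)=W_v(J_Ng^\iota)$ form a Whittaker model of $\pi\circ\iota$. Let $\CF$ be the operator on $L^2(U_n\backslash H,\psi)$ taking $W_v(h)$ to $\widetilde W_v(J_nh^\iota)$. By the definition of $E$,
\begin{equation}\label{EF}
E=\CF^{-1}D^{-1}\CF .
\end{equation}

The space of $H$-invariant functionals on $\pi\otimes\sigma$ is one-dimensional, so $\CF$ is a multiplier. The local functional equation \cite{Ja} says that this multiplier is $\pm\gamma(\frac12,\sigma)$. Here the sign depends only on $\sigma(-1)$, and
$$\gamma(s,\sigma)=\epsilon\prod_{j=1}^{nN}\frac{\G_\R(1-s+\bar\mu_j)}{\G_\R(s+\mu_j)},\qquad|\epsilon|=1,\quad\Re\mu_j\ge0,$$
is the gamma factor of $\pi\times\sigma$. It satisfies $\gamma(s,\sigma_\tau)=\gamma(s+i\tau,\sigma)$. Put $Q(\sigma)=\prod_j(1+|\mu_j|)$. For $c$ in a compact subset of $(-\frac12,\frac12)$, Stirling's formula gives the first of the estimates
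\begin{equation}\label{stirling}
|\gamma(\tfrac12+c,\sigma)|\asymp Q(\sigma)^{-c},\qquad Q(\sigma_\tau)\le(1+|\tau|)^{nN}Q(\sigma).
\end{equation}
The second is the triangle inequality.

For $xy\ne0$ and fixed $0\le a,b<\frac12$ we consider the non-negative Hermitian form
$$\rho_{a,b}(x,y;v)=\|E_y^{-b}D_x^{-a}v\|^2,\qquad v\in V_0 .$$

\begin{lem}\label{commute}
The form $\rho_{a,b}$ is finite, and
\begin{equation}\label{rhoQ}
\rho_{a,b}(x_0,y_0;v)\asymp\|Q^{-b}D^{b-a}v\|^2 .
\end{equation}
There is $C=C(n,a,b)$ such that, for all real $\tau$, each of
$$\|E_y^{-b}D_x^{-a+i\tau}v\|^2\qquad\text{and}\qquad\|D_x^{-a}E_y^{-b+i\tau}v\|^2$$
lies between $C^{-1}(1+|\tau|)^{-C}$ and $C(1+|\tau|)^C$ times $\rho_{a,b}(x,y;v)$.
\end{lem}

\begin{proof}
The group $G$ is transitive on pairs with $xy=1$, and the three quantities have the same homogeneity in $x$ and in $y$. So we may take $(x,y)=(x_0,y_0)$. For $0\le\Re z\le a$ and $0\le\Re\zeta\le b$ put
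$$m_{z,\zeta}(\sigma)=\frac{\gamma(\frac12+\zeta-z,\sigma)}{\gamma(\frac12-z,\sigma)} .$$
This is holomorphic in $z$ and $\zeta$. By \eqref{stirling}, $|m_{z,\zeta}|$ and $Q^{-\Re\zeta}$ bound each other up to a factor polynomial in $|z|+|\zeta|$. In particular $m_{z,\zeta}$ is a bounded operator. From \eqref{shift} and \eqref{EF} we get
$$E^{-\zeta}=m_{0,\zeta}D^\zeta\quad(\Re\zeta=0),\qquad D^{-z}m_{0,\zeta}=m_{z,\zeta}D^{-z}\quad(\Re z=0).$$

Both identities extend off the imaginary axis. For the first, let $u$ be in the domain of $D^b$, and let $u'$ have compact $E$-spectrum in $(0,\infty)$. The functions $\la u,E^{-\bar\zeta}u'\ra$ and $\la m_{0,\zeta}D^\zeta u,u'\ra$ are continuous on the strip $0\le\Re\zeta\le b$, holomorphic inside it, and equal on its left edge. Hence they coincide. The vectors $u'$ form a core, so $u$ is in the domain of $E^{-\zeta}$ and $E^{-\zeta}u=m_{0,\zeta}D^\zeta u$. The same argument proves the second identity on the domain of $D^{-a}$.

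For $v\in V_0$ we conclude that
$$E^{-\zeta}D^{-z}v=m_{0,\zeta}D^{\zeta-z}v,\qquad D^{-z}E^{-\zeta}v=m_{z,\zeta}D^{\zeta-z}v .$$
Take $\Re z=a$ and $\Re\zeta=b$. By \eqref{shift} and \eqref{stirling}, both norms are comparable to $\|Q^{-b}D^{b-a}v\|$, up to factors polynomial in $|z|+|\zeta|$.
\end{proof}

\subsection{The Rankin--Selberg identity}
Write $L(s)=L(s,F\times\bar F)$ and let $R$ be its residue at $s=1$. Let $(v_\omega)$ be a measurable family of vectors in $V_0$, indexed by unit rows $\omega$. For $s>1$,
\begin{equation}\label{RS}
\int_X\sum_{0\ne x\in\Lambda_g}\frac{|\nu(v_{x/|x|})(g)|^2}{|x|^{Ns}}\,dg=c_n'\,\frac{L(s)}R\int\|D_\omega^{(s-1)/2}v_\omega\|^2\,d\omega .
\end{equation}
To see this, unfold the sum over primitive vectors and write $g=pk$, $\omega=x_0k$. The integral over $p$ is given by Parseval's formula for the Whittaker expansion \cite{JS}:
$$\zeta(Ns)\int_{(\G\cap P)\backslash P}|\nu(v)(p)|^2d(p)^s\,d_lp=c(F)L(s)\|D^{(s-1)/2}v\|^2 .$$
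Taking $v_\omega=e_0$ and comparing residues at $s=1$ shows that $c(F)R$ depends only on $n$.

Put $\CL=L(1+\eps)/R$. Xiannan Li's bound at the edge of the critical strip \cite{Li} gives $L(1+\eps)\ll T^\eps$ and $R\ll T^\eps$. By \eqref{first},
\begin{equation}\label{Li}
\CL\ll T^\eps|A_F(1)|^2 .
\end{equation}

Let $\hgt(g)$ be the reciprocal of the length of a shortest nonzero vector of $\Lambda_g$. By Minkowski's theorem $\hgt\gg1$. The series $L(s)$ has non-negative coefficients, so \eqref{RS} and \eqref{moments} give
\begin{equation}\label{tail}
\int_X\hgt(g)^{Ns}|F(g)|^2\,dg\ll\Delta^{s-1}\CL\qquad\text{for fixed }s\ge2 .
\end{equation}

\section{Lattices and Hermitian forms}\label{lattices}

Fix $C\ge1$. In this section $\Lambda$ is a lattice of rows of covolume one, $\Lambda^*$ is its dual, $0<t\le1$, and
$$\CX=\{x\in\Lambda:0<|x|\le Ct\},\qquad\CY=\{y\in\Lambda^*:0<|y|\le C/t\}.$$
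We assume that $x_*y_*=1$ for some $x_*\in\CX$ and $y_*\in\CY$. Implied constants do not depend on $\Lambda$ or $t$.

\subsection{Lattice points}

\begin{lem}\label{count}
There are integers $k,l\ge0$ with $k+l\le n$ such that the following hold.
\begin{enumerate}
\item For fixed $s>k$ and $s'>l$, uniformly in $g\in G$,
$$\sum_{x\in\CX}|xg|^{-s}\ll\max_{x\in\CX}|xg|^{-s},\qquad\sum_{y\in\CY}|g^{-1}y|^{-s'}\ll\max_{y\in\CY}|g^{-1}y|^{-s'} .$$
\item If $k=0$, then $\#\CX\ll1$.
\item $\#\CY\ll t^{-N}\#\CX$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $L_1$ be the real span of the $x\in\Lambda$ with $|x|\le t/(2C)$. Let $L_2$ be the span of the $y\in\Lambda^*$ with $|y|\le1/(2Ct)$. Put $k=\dim L_1$ and $l=\dim L_2$. The pairing between $\Lambda$ and $\Lambda^*$ is integral, so $L_1$ annihilates $\CY$ and $L_2$ annihilates $\CX$. Hence $x_*\notin L_1$, and $L_2$ annihilates $L_1+\R x_*$. This gives $k+l\le n$.

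Cut $\CY$ into $O(1)$ pieces of diameter at most $1/(2Ct)$. The difference of two distinct points of one piece belongs to $\CY\cap L_2$. So each piece lies in an affine space of dimension $l$, and it is $r$-separated for the norm $|g^{-1}y|$, where $r=\min_{\CY}|g^{-1}y|$. Therefore $\CY$ has $O(2^{jl})$ points with $|g^{-1}y|\le2^jr$. Summing over $j\ge0$ proves the second bound in (1). The same argument for $\CX$ proves the first bound and (2).

Any set of diameter $t$ contains at most $1+\#\CX$ points of $\Lambda$. By Poisson summation,
\[
\#\CY\ll\sum_{y\in\Lambda^*}e^{-\pi t^2|y|^2}=t^{-N}\sum_{x\in\Lambda}e^{-\pi|x|^2/t^2}\ll t^{-N}\#\CX .\qedhere
\]
\end{proof}

\subsection{Average bound}
We perturb the two lattices by tiny rotations. Let $0<\delta<1$. Let $o_1,o_2$ be independent and uniformly distributed in the ball of radius $\delta$ about the identity of $K$, and write $\Ex$ for the expectation. Almost surely $xo_1o_2^{-1}y\ne0$ for all $x\in\CX$ and $y\in\CY$.

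Put $c_0=\frac12-2\eps+\frac\eps N<\frac12$. Define two Hermitian forms on $V_0$ by
\begin{align*}
\CM_\Lambda(v)&=\sum_{0\ne x\in\Lambda}|x|^{-N(1+\eps)}\,\Ex\,\|D_{xo_1/|x|}^{-c_0}v\|^2,\\
\CM^*_\Lambda(v)&=\sum_{0\ne y\in\Lambda^*}|y|^{-N(1+\eps)}\,\Ex\,\|E_{o_2^{-1}y/|y|}^{-c_0}v\|^2 .
\end{align*}

\begin{thm}\label{average}
Suppose that $\delta$, $t$ and the lengths of all nonzero vectors of $\Lambda$ and $\Lambda^*$ are $\gg T^{-O(1)}$. Then there are $a,b\ge0$ with $a+b<\frac12$, taken from a finite set depending only on $n$ and $\eps$, such that for all $v\in V_0$
\begin{multline}\label{ave}
\Ex\sum_{x\in\CX,\,y\in\CY}\rho_{a,b}(t^{-1}xo_1,\,to_2^{-1}y;\,v)\\
\ll T^{O(\eps)}\min\{\#\CX,t^{-N\kappa}\}\bigl(\CM_\Lambda(v)+\CM^*_\Lambda(v)\bigr).
\end{multline}
\end{thm}

Under these hypotheses $\#\CX$ and $\#\CY$ are $\ll T^{O(1)}$. By homogeneity we also have
\begin{equation}\label{toM}
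\sum_{x\in\CX}\Ex\|D_{xo_1}^{-c_0}v\|^2\ll T^{O(\eps)}\CM_\Lambda(v),\qquad\sum_{y\in\CY}\Ex\|E_{o_2^{-1}y}^{-c_0}v\|^2\ll T^{O(\eps)}\CM^*_\Lambda(v).
\end{equation}

\subsubsection{Positive measures}
We first write the forms $\rho_{a,b}$ as moments of positive measures. Fix a nonzero $\chi\in C_c^\infty(0,\infty)$. For $v\in V_0$ define measures on $(0,\infty)\times G$ by
\begin{align*}
d\eta_x(r,g)&=\Delta\,|\la\chi(D_x/r)v,\pi(g)e_0\ra|^2\,dg\,dr/r,\\
d\eta^*_y(r,g)&=\Delta\,|\la\chi(E_y/r)v,\pi(g)e_0\ra|^2\,dg\,dr/r .
\end{align*}
The point is that $\eta_x$ does not depend on $y$, and $\eta_y^*$ does not depend on $x$.

\begin{lem}\label{measure}
Fix $0<a,b<\frac12$. If $xy\ne0$, then
$$\rho_{a,b}(x,y;v)\asymp\int r^{-2a}(\Delta|g^{-1}y|^N)^{-2b}\,d\eta_x\asymp\int r^{-2b}(\Delta|xg|^N)^{-2a}\,d\eta^*_y .$$
\end{lem}

\begin{proof}
Write $u^a\chi(u)=\int\phi(\tau)u^{i\tau}d\tau$ with a nonzero Schwartz function $\phi$. Then
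$$r^{-a}\chi(D_x/r)v=\int\phi(\tau)\,r^{-i\tau}D_x^{-a+i\tau}v\,d\tau .$$
By Lemma \ref{commute}, the closed operator $E_y^{-b}$ may be applied under the integral sign. By Lemma \ref{ortho} and Plancherel's formula in $\log r$, the first integral in the statement is comparable to
$$\int\|E_y^{-b}r^{-a}\chi(D_x/r)v\|^2\,\frac{dr}r=2\pi\int|\phi(\tau)|^2\,\|E_y^{-b}D_x^{-a+i\tau}v\|^2\,d\tau .$$
This is $\asymp\rho_{a,b}(x,y;v)$ by Lemma \ref{commute}. The second integral is treated in the same way, using $\|D_x^{-a}E_y^{-b+i\tau}v\|$.
\end{proof}

\subsubsection{Proof of Theorem \ref{average}}
Let $k,l$ be as in Lemma \ref{count}.

\emph{A first choice of exponents.} Take $(a,b)=(c_0,0)$. The left side of \eqref{ave} is then
$$t^{2Nc_0}\,\#\CY\sum_{x\in\CX}\Ex\|D_{xo_1}^{-c_0}v\|^2\ll T^{O(\eps)}\,\#\CX\;\CM_\Lambda(v),$$
by Lemma \ref{count}(3) and \eqref{toM}. This proves the theorem if $\#\CX\le t^{-N\kappa}$. By Lemma \ref{count}(2) it also proves it if $k=0$. It remains to prove \eqref{ave} with the factor $t^{-N\kappa}$ when $k\ge1$. In that case $l\le N-2$.

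\emph{Two further choices.} Put
$$b_1=\frac l{2N}+2\eps,\qquad b_2=\frac l{2N}+3\eps,\qquad a_i=\frac12-\eps-b_i .$$
Since $k+l\le N-1$ and $\eps<1/(10N)$,
$$\eps<b_1<b_2<\tfrac12,\qquad\eps<a_2<a_1<\tfrac12,\qquad 2Nb_1>l,\qquad 2Na_2>k .$$
Fix $o_1,o_2$ outside the null set above, and put $\CX'=\CX o_1$, $\CY'=o_2^{-1}\CY$. Consider the finite numbers
$$S_i=\sum_{x\in\CX',\,y\in\CY'}\rho_{a_i,b_i}(x,y;v)\qquad(i=1,2).$$
We bound each of them in terms of the other.

Put $q(g)=\Delta\min_{y\in\CY'}|g^{-1}y|^N$. By Lemma \ref{measure} and Lemma \ref{count}(1),
$$S_1\ll\sum_{x\in\CX'}\int r^{-2a_1}q^{-2b_1}\,d\eta_x .$$
The point $(a_1,b_1)$ lies strictly between $(a_2,b_2)$ and $(\frac12-2\eps,\eps)$ on the line $a+b=\frac12-\eps$. At $(a_2,b_2)$ the same expression is $\ll S_2$, because a maximum is at most a sum. H\"older's inequality gives, with a fixed $\vartheta\in(0,1)$,
\begin{equation}\label{H1}
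S_1\ll S_2^{1-\vartheta}M^\vartheta,\qquad M=\sum_{x\in\CX'}\int r^{-1+4\eps}q^{-2\eps}\,d\eta_x .
\end{equation}

Now exchange rows and columns. Put $q^*(g)=\Delta\min_{x\in\CX'}|xg|^N$. Using the measures $\eta_y^*$ and the inequalities $2Na_2>k$ and $\eps<a_2<a_1$, we get, with a fixed $\vartheta'\in(0,1)$,
\begin{equation}\label{H2}
S_2\ll S_1^{1-\vartheta'}(M^*)^{\vartheta'},\qquad M^*=\sum_{y\in\CY'}\int r^{-1+4\eps}(q^*)^{-2\eps}\,d\eta^*_y .
\end{equation}
If $S_1\ge S_2$, then \eqref{H1} gives $S_1\ll M$. If $S_2\ge S_1$, then \eqref{H2} gives $S_2\ll M^*$. In both cases
\begin{equation}\label{closed}
S_1\ll M+M^* .
\end{equation}

\emph{Averaging over the rotations.} For any nonzero matrix $A$, the mean of $|A\omega|^{-1/2}$ over the unit sphere is $\ll\|A\|^{-1/2}$, where $\|A\|$ is the operator norm. The law of $o_2$ has density $\ll\delta^{-\dim K}$ with respect to Haar measure. Hence
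$$\Ex\sum_{y\in\CY}|g^{-1}o_2^{-1}y|^{-1/2}\ll T^{O(1)}\|g^{-1}\|^{-1/2}.$$
Since $4N\eps<1$, Jensen's inequality gives
$$\Ex\,q(g)^{-2\eps}\ll T^{O(\eps)}\|g^{-1}\|^{-2N\eps}.$$
As $|\det g|=1$, we have $\|g^{-1}\|^N\ge\|g\|\ge|xg|/|x|$. So for $x\in\CX'$ the last bound is $\ll T^{O(\eps)}(\Delta|xg|^N)^{-2\eps/N}$.

The measures $\eta_x$ with $x\in\CX'$ do not depend on $o_2$. We average $M$ over $o_2$ and apply Lemma \ref{ortho} and the spectral theorem for $D_x$:
\begin{align*}
\Ex_{o_2}M&\ll T^{O(\eps)}\sum_{x\in\CX'}\int r^{-1+4\eps}\,\|D_x^{-\eps/N}\chi(D_x/r)v\|^2\,\frac{dr}r\\
&\ll T^{O(\eps)}\sum_{x\in\CX'}\|D_x^{-c_0}v\|^2 .
\end{align*}
By \eqref{toM}, $\Ex M\ll T^{O(\eps)}\CM_\Lambda(v)$. Averaging first over $o_1$, we get in the same way $\Ex M^*\ll T^{O(\eps)}\CM^*_\Lambda(v)$.

For $(a,b)=(a_1,b_1)$ the left side of \eqref{ave} equals
$$t^{2N(a_1-b_1)}\,\Ex S_1=t^{N-2l-10N\eps}\,\Ex S_1 .$$
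Since $2l-N\le N-4\le N\kappa$, the theorem follows from \eqref{closed}.\qed

\section{Restriction to the closed orbit}\label{restriction}

Fix a small symmetric compact neighborhood $H_0$ of the identity in $H$.

\subsection{Spectral density of the spherical vector}

\begin{lem}\label{density}
Fix $a,b\ge0$ with $a+b<\frac12$. For $v\in V_0$,
$$\int_{H_0}|\la v,\pi(h)e_0\ra|^2\,dh\ll\rho_{a,b}(x_0,y_0;v).$$
\end{lem}

\begin{proof}
Put $c=b-a\in(-\frac12,\frac12)$. By \eqref{semi}, the left side is
\begin{equation}\label{conv}
\ll\int_H|\la D^cv,\pi(h)D^{-c}e_0\ra|^2\,dh .
\end{equation}
The vector $D^{-c}e_0$ is $O(n)$-fixed. Its spectral measure is thus carried by the spherical representations $\sigma_\beta$, $\beta\in\R^n$, which we label so that $Q(\sigma_\beta)=\prod_{j,k}(1+|\alpha_j-\beta_k|)$.

We compute the density $w$ of this measure with respect to the Plancherel measure of $H/O(n)$. Up to constants depending on $n$ and $c$, and with completed Whittaker functions, the following hold.
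\begin{itemize}
\item The Rankin--Selberg integral at $\frac12-c$ has absolute value equal to that of $\prod_{j,k}\G_\R(\frac12-c+i\alpha_j-i\beta_k)$, by \cite{St1}.
\item The Whittaker function of $\pi$ has squared Kirillov norm equal to $\prod_{i\ne j}\G_\R(1+i\alpha_i-i\alpha_j)$, by \cite{St2}.
\item The Whittaker--Plancherel measure is $\prod_{k\ne l}\G_\R(i\beta_k-i\beta_l)^{-1}d\beta$, by \cite{Wa}, \cite{GK}.
\item The Plancherel measure of $H/O(n)$ is the preceding measure times $\prod_{k\ne l}\G_\R(1+i\beta_k-i\beta_l)$, by \cite{He}.
\end{itemize}
Therefore
\begin{equation}\label{w}
w(\beta)\asymp\frac{\prod_{j,k}|\G_\R(\frac12-c+i\alpha_j-i\beta_k)|^2}{\prod_{i\ne j}\G_\R(1+i\alpha_i-i\alpha_j)\prod_{k\ne l}\G_\R(1+i\beta_k-i\beta_l)}\asymp Q^{-\frac12-c}e^{-\pi Z/2},
\end{equation}
where
$$Z=\sum_{j,k}|\alpha_j-\beta_k|-\sum_{i<j}|\alpha_i-\alpha_j|-\sum_{k<l}|\beta_k-\beta_l| .$$
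Let $m(u)=\#\{j:\alpha_j\le u\}-\#\{k:\beta_k\le u\}$. Counting the pairs separated by $u$ gives $Z=\int m(u)(m(u)-1)\,du$. So $Z\ge0$, with equality when $\beta$ interlaces $\alpha$ (compare \cite{LLY}). Since $\frac12+c\ge2b$, we get $w\ll Q^{-2b}$.

Identify the spherical part of $V|_H$ with $L^2(H/O(n))$. Then $D^{-c}e_0$ becomes a bi-invariant function whose spherical transform has modulus $w^{1/2}$, and the matrix coefficient in \eqref{conv} is a convolution with it. So the integral in \eqref{conv} equals $\|w^{1/2}D^cv\|^2$, where $w$ is extended by zero. This is $\ll\|Q^{-b}D^{b-a}v\|^2$, and \eqref{rhoQ} finishes the proof.
\end{proof}

\subsection{Test vectors}
We next represent $F$ near a point $g\in X$ by vectors of $V_0$. Let $\Omega\subset G$ be compact, and let $\Psi$ be a measurable function on $\Omega$ with $|\Psi|\le1$. Put
$$\xi_g=\xi_g^\Psi=\int_\Omega\overline{\Psi(g')F(gg')}\,\pi(g')e_0\,dg'\in V_0 .$$

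\begin{lem}\label{reproduce}
Let $\Omega_0\subset G$ be compact. There are $\Omega$, functions $\Psi_j$ as above and a summable sequence $p_j\ge0$, all independent of $F$, such that
$$|F(gg_0)|^2\ll\Delta^2\sum_jp_j\,|\la\xi_g^{\Psi_j},\pi(g_0)e_0\ra|^2\qquad(g\in X,\ g_0\in\Omega_0).$$
\end{lem}

\begin{proof}
Let $\varphi(g)=\la\pi(g)e_0,e_0\ra$. We begin with the usual local estimate (compare \cite{Sa1}). Fix a Paley--Wiener function $\phi$ which is non-negative at real points and has $\phi(0)=1$. Let $f$ be the bi-$K$-invariant function with spherical transform $\alpha'\mapsto\sum_{s}\phi(s\alpha'-\alpha)$, where $s$ runs over the Weyl group. It is supported in a fixed compact set \cite{He}, and $|\int f\bar\varphi|\ge1$. The Plancherel density is $\ll\prod_{i<j}(1+|\alpha'_i-\alpha'_j|)$, so $\|f\|_2^2\ll\Delta$.

Fix a bi-$K$-invariant $\Phi\in C_c^\infty(G)$, non-negative and equal to one on that compact set. By Cauchy--Schwarz, $I_0=\int\Phi|\varphi|^2\gg\Delta^{-1}$. The vector $\int\Phi(g')\overline{\varphi(g')}\pi(g')e_0\,dg'$ is $K$-fixed, so it equals $I_0e_0$. Applying $\nu$ and evaluating at $gg_0$, we obtain
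$$I_0F(gg_0)=\int_G\Phi(g_0^{-1}g')\,F(gg')\,\la\pi(g_0)e_0,\pi(g')e_0\ra\,dg' .$$

Take $\Omega=\Omega_0\cdot\operatorname{supp}\Phi$. Using a finite partition of unity and Fourier series in $g_0$, write
$$\Phi(g_0^{-1}g')=\sum_jp_j\,c_j(g_0)\Psi_j(g')\qquad(g_0\in\Omega_0,\ g'\in\Omega),$$
with $|c_j|\le1$, $|\Psi_j|\le1$ and $\sum p_j<\infty$. Insert this and apply Cauchy--Schwarz in $j$.
\end{proof}

The next lemma takes the place of the geometric inequality of \cite{Re}.

\begin{lem}\label{geometric}
Uniformly in $\Psi$ and $\delta$, and for fixed $s\ge2$,
\begin{align}
\int_X\bigl(\CM_{\Lambda_g}(\xi_g)+\CM^*_{\Lambda_g}(\xi_g)\bigr)\,dg&\ll T^{O(\eps)}\Delta^{-2}\CL,\label{geo1}\\
\int_X\hgt(g)^{Ns}\|\xi_g\|^2\,dg&\ll\Delta^{s-1}\CL .\label{geo2}
\end{align}
\end{lem}

\begin{proof}
We have $\|\xi_g\|^2\ll\int_\Omega|F(gg')|^2dg'$, and $\hgt(gg')\asymp\hgt(g)$ for $g'\in\Omega$. So \eqref{geo2} follows from \eqref{tail}.

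Define $\CP:V\to L^2(\Omega)$ by $\CP v(g')=\la v,\pi(g')e_0\ra$. Then
$$\la v,\xi_g\ra=\nu(\CP^*\Psi\CP v)(g).$$
For each unit row $\omega'$ choose an orthonormal basis $(u_{i,\omega'})$ of $V$ in the domain of $D_{\omega'}^{-c_0}$. This can be done measurably, by rotating one such basis. Expand $\|D_{\omega'}^{-c_0}\xi_g\|^2$ in this basis and apply \eqref{RS} with $s=1+\eps$ to each term. We get
\begin{equation}\label{HS}
\int_X\CM_{\Lambda_g}(\xi_g)\,dg=c_n'\CL\;\Ex\int\sum_i\|D_\omega^{\eps/2}\CP^*\Psi\CP D_{\omega o_1}^{-c_0}u_{i,\omega o_1}\|^2\,d\omega .
\end{equation}

Lemma \ref{ortho} gives $\|\CP v\|^2\ll\Delta^{\eps-1}\|D_\omega^{-\eps/2}v\|^2$. By duality, the operator $D_\omega^{\eps/2}\CP^*$ has squared norm $\ll\Delta^{\eps-1}$. By \eqref{moments},
$$\sum_i\|\CP D_{\omega'}^{-c_0}u_{i,\omega'}\|^2=\int_\Omega\|D_{\omega'}^{-c_0}\pi(g')e_0\|^2\,dg'\ll\Delta^{-2c_0}.$$
Thus \eqref{HS} is $\ll\CL\Delta^{\eps-1-2c_0}\ll T^{O(\eps)}\Delta^{-2}\CL$. The bound for $\CM^*$ is the same bound for the dual form.
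\end{proof}

\subsection{Proof of Theorem B}
By passing to the dual form, it suffices to treat the part $|\det h|\ge1$ of the integral. Call it $I$.

\emph{Averaging over the group.} Let $\CU\subset G$ be a small compact transversal to $H$ through the identity. Then $H\times\CU\to G$ is injective, and Haar measure on $H\CU$ has the form $dh\,du$. Dilating a ball by a bounded factor changes its number of lattice points by a bounded factor, so $\varpi(hh')\asymp\varpi(h)$ for $h'\in H_0$. Hence
$$I\ll\int_\CU\int_{\G_H\backslash H,\ |\det h|\ge1/2}\ \int_{H_0}|F(hh')|^2\,dh'\,\frac{dh}{\varpi(h)}\,du .$$
Fold the integral over $\G_H\backslash H\CU$ onto $X$. The fiber over $g$ consists of the cosets $\gamma\in\G_H\backslash\G$ with $\gamma g=hu\in H\CU$, and for these $F(hh')=F(gu^{-1}h')$. Put
$$J_u(v)=\int_{H_0}|\la v,\pi(u^{-1}h')e_0\ra|^2\,dh',\qquad B(g)=\sum_{\substack{\gamma g=hu\\|\det h|\ge1/2}}\frac{J_u(\xi_g)}{\varpi(h)} .$$
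By Lemma \ref{reproduce} and \eqref{Li}, it is enough to prove, uniformly in $\Psi$, that
\begin{equation}\label{enough}
\int_XB(g)\,dg\ll T^{O(\eps)}\Delta^{-2}\CL .
\end{equation}

To each term of $B(g)$ attach the vectors
$$x=x_0\gamma g=|\det h|^{-1/N}x_0u\in\Lambda_g,\qquad y=(\gamma g)^{-1}y_0=|\det h|^{1/N}u^{-1}y_0\in\Lambda_g^* .$$
They satisfy $xy=1$ and $|x||y|\asymp1$. They determine the coset of $\gamma$, because $\G_H$ is the stabilizer of $(x_0,y_0)$ in $\G$.

\emph{The high part of the cusp.} Nonzero vectors of $\Lambda_g$ have length at least $\hgt(g)^{-1}$. By Minkowski's second theorem, those of $\Lambda_g^*$ have length $\gg\hgt(g)^{-n}$. So $B(g)$ has $\ll\hgt(g)^{C_1}$ terms, for some $C_1=C_1(n)$. Each term is $\ll\|\xi_g\|^2$.

Fix $s\ge2$ with $Ns\ge C_1+1$, and then a large $C_2=C_2(n)$ with $\Delta^{s+1}\ll T^{C_2}$. By \eqref{geo2}, the region $\hgt(g)>T^{C_2}$ contributes
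$$\ll T^{-C_2}\Delta^{s-1}\CL\ll\Delta^{-2}\CL$$
to \eqref{enough}.

\emph{The remaining part.} Let $\hgt(g)\le T^{C_2}$ and put $\delta=T^{-C_2-1}$. Group the terms of $B(g)$ according to the largest integral power $t$ of $2$ not exceeding $\min\{1,|\det h|^{-1/N}\}$. There are $O(\log T)$ non-empty groups. Fix one of them.

For a suitable $C=C(n)$, its pairs $(x,y)$ lie in the set $\CX\times\CY$ of Section \ref{lattices}, with $\Lambda=\Lambda_g$. The hypotheses of Theorem \ref{average} hold. Let $a,b$ be the exponents it provides. Since $\Lambda_g=|\det h|^{-1/N}(\Z^nh\oplus\Z)u$, we have $\#\CX\ll\theta(h)$, and so
\begin{equation}\label{weight}
\min\{\#\CX,t^{-N\kappa}\}\ll\varpi(h)
\end{equation}
for every term in the group.

The map $u\mapsto(x_0u,u^{-1}y_0)$ is a submersion of $G$ onto the quadric $xy=1$. Hence for each term and each $o_1,o_2$ there are $u'=u+O(\delta)$ in $G$ and $c'=1+O(\delta)$ such that
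$$x_0u'=x_0uo_1,\qquad u'^{-1}y_0=c'o_2^{-1}u^{-1}y_0 .$$
The first derivatives of $e_0$ have norm $\ll\lambda^{1/2}\ll T$, so
$$J_u(\xi_g)\ll J_{u'}(\xi_g)+\delta^2T^2\|\xi_g\|^2 .$$
Lemma \ref{density}, applied to $\pi(u')\xi_g$, gives
$$J_{u'}(\xi_g)\ll\rho_{a,b}(x_0u',u'^{-1}y_0;\xi_g)\asymp\rho_{a,b}(t^{-1}xo_1,to_2^{-1}y;\xi_g).$$

Sum over the terms of the group, take the expectation, and apply Theorem \ref{average} together with \eqref{weight}. Summing over the groups, we obtain
$$B(g)\ll T^{O(\eps)}\bigl(\CM_{\Lambda_g}(\xi_g)+\CM^*_{\Lambda_g}(\xi_g)\bigr)+T^{-2C_2}\hgt(g)^{C_1}\|\xi_g\|^2 .$$
Lemma \ref{geometric} now gives \eqref{enough}. Since $\eps$ is arbitrary and $T\asymp\lambda^{1/2}$, Theorem B follows.\qed

\subsection{Proof of Theorem A and the corollaries}
For $n\le3$ we have $\kappa=0$, hence $\varpi=1$. This proves Theorem A.

For Corollary B it suffices to check that $\varpi\ll1$ on $\Sigma$. Under condition (1) we have $\varpi\le C^\kappa$. Under condition (2), the lattice $\Z^nh$ and its dual, rescaled to covolume one, lie in a fixed compact set. So $\theta(h)\ll1$ if $|\det h|\ge1$, and $\theta(h^\iota)\ll1$ otherwise.

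For Corollary A, keep only the tempered cusp forms in the spectral expansion \cite[Proposition 2.1]{LLY}. This is Bessel's inequality, and it gives
$$\CN(F)\gg|A_F(1)|^2\sum_f|A_f(1)|^2\int_\R|L(\tfrac12+it,F\times\bar f)|^2\,w(t+\beta)\,dt,$$
where $w$ is the density \eqref{w} with $c=0$. For $t\in I(f)$ we have $Z=0$, so $w\asymp Q^{-1/2}$. If $I(f)$ is non-empty, then $\beta\ll T$, and \eqref{first} and \cite{Li} give $|A_f(1)|^2\gg\lambda^{-\eps}$. Apply Theorem A and cancel $|A_F(1)|^2$.\qed

\end{document}
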